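\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\eps{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pa}{\partial}
\newcommand{\mf}[1]{\mathbf{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Triple junctions: a dimension-free inequality]{On triple junctions in phase separation: a sharp Gaussian inequality and Bishop's conjecture in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

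\begin{abstract}
We consider triples of functions with pairwise disjoint supports in $\R^N$, endowed with the Gaussian measure $\gamma$. For every $N\ge 2$ we prove that
\[
\sum_{i=1}^3\frac{\int|\nabla v_i|^2\,d\gamma}{\int v_i^2\,d\gamma}\ge\frac92,
\]
with equality only for the standard triple junction. This dimension-free, three-phase form of the Friedland--Hayman inequality implies Bishop's conjecture on spheres of every dimension. It also gives the optimal exponent in the elliptic and parabolic three-phase monotonicity formulae. As an application we show that, in a strongly competing system with arbitrary positive couplings and competition parameter $\beta$, the smallest of any three densities is $O(\beta^{-3/10})$. This rate is optimal.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the points at which three phases meet in models of spatial segregation. The motivating example is the system
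\begin{equation}\label{system}
-\Delta u_{i,\beta}=f_{i,\beta}(x,u_{i,\beta})-\beta u_{i,\beta}\sum_{j\ne i}a_{ij}u_{j,\beta}^2\quad\text{in }\Omega\subset\R^N,\qquad i=1,\dots,k,
\end{equation}
with $u_{i,\beta}>0$ and $a_{ij}>0$, which describes mixtures of Bose--Einstein condensates and approximates optimal partition problems. For symmetric couplings, bounded families of solutions converge as $\beta\to+\infty$ to functions with disjoint supports, see \cite{CL,NTTV,SZlip,TT}. Soave and Zilio \cite{SZ} measured the speed of this process. They showed that the smaller of any two densities is $O(\beta^{-1/4})$; the matching lower bound near regular points is due to Wang \cite{Wa17}. At singular points of the interface they obtained the faster rate $\beta^{-3/10+\eps}$, assuming that $a_{ij}=1$ and that the limit is nontrivial \cite[Theorem 1.9]{SZ}.

The sharp theory for two densities rests on a geometric fact. For an open set $\omega\subset\S^{N-1}$ with first Dirichlet eigenvalue $\lambda_1(\omega)$, define the \emph{characteristic constant} $\alpha(\omega)\ge0$ by $\alpha(\alpha+N-2)=\lambda_1(\omega)$. Friedland and Hayman \cite{FH} proved that $\alpha(\omega_1)+\alpha(\omega_2)\ge2$ for disjoint sets, and this yields the Alt--Caffarelli--Friedman monotonicity formula \cite{ACF}. The strongest form of their inequality is the Gaussian one, due to Beckner, Kenig and Pipher, which contains all dimensions at once and also gives the parabolic formula of Caffarelli \cite{Ca93}; see \cite[Chapter 12]{CS}. For three phases it is natural to ask for:
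\begin{itemize}
\item the optimal partition of the sphere, and of Gaussian space;
\item the optimal exponent in the monotonicity formulae;
\item the optimal decay rate in \eqref{system} at the points where three densities meet.
\end{itemize}

In 1992 Bishop \cite[Conjecture 6]{Bi} conjectured that three equal lunes are optimal for the sum. See \cite[Conjecture 1.2]{HHT} for the statement on $\S^2$, \cite[Problem 1.5]{OV} for the problem in arbitrary dimension, and \cite{ER} for numerical evidence. Conti, Terracini and Verzini \cite{CTVf} showed that this problem determines the exponent in the three-phase monotonicity formula, and that the exponent is larger than the one coming from the two-phase theory. The closest results to ours concern the \emph{largest} of the three eigenvalues. The lunes minimize it on $\S^2$ by a theorem of Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT}, and on $\S^{N-1}$ by the work of Soave and Terracini \cite{ST} and Ognibene and Velichkov \cite{OV}. Sundqvist \cite{Su} recently proved the corresponding statement for the disc and for the planar harmonic oscillator. These results do not determine the minimal sum, because a partition minimizing the sum might have unequal eigenvalues. Moreover, the symmetrization used for two sets does not keep three sets disjoint.

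We answer the three questions in every dimension. As for two phases, the basic result is the Gaussian one.

\subsection{Main results: the three-phase inequality}

Let $\gamma(x)=(2\pi)^{-N/2}e^{-|x|^2/2}$ and $d\gamma=\gamma\,dx$. For $v\in H^1(\gamma)\setminus\{0\}$ we set
\[
R(v):=\frac{\int_{\R^N}|\nabla v|^2\,d\gamma}{\int_{\R^N}v^2\,d\gamma}.
\]
Let $(r,\theta)$ be polar coordinates in the variables $(x_1,x_2)$. We define the sectors $S_i:=\{r>0,\ |\theta-2\pi i/3|<\pi/3\}$ and the functions $Y_i:=r^{3/2}|\cos(3\theta/2)|\,1_{S_i}$, for $i=1,2,3$.

\begin{definition}
We denote by $\cA_N$ the set of triples $\mf v=(v_1,v_2,v_3)$ of nonnegative, nontrivial functions in $H^1(\gamma)$ such that $v_iv_j=0$ a.e.\ for $i\ne j$. We call $\mf v$ a \emph{$Y$-triple} if $v_i=c_i\,Y_i\circ O$ for some $c_i>0$ and some $O\in O(N)$.
\end{definition}

\begin{theorem}\label{thm: gauss}
Let $N\ge2$. Every $\mf v\in\cA_N$ satisfies
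\[
R(v_1)+R(v_2)+R(v_3)\ge\frac92,
\]
and equality holds if and only if $\mf v$ is a $Y$-triple.
\end{theorem}

Applying this to homogeneous functions, we obtain Bishop's conjecture in all dimensions, in the strong form involving the characteristic constants.

\begin{theorem}\label{thm: sphere}
Let $N\ge2$, and let $\omega_1,\omega_2,\omega_3\subset\S^{N-1}$ be nonempty, open and pairwise disjoint. Then
\[
\alpha(\omega_1)+\alpha(\omega_2)+\alpha(\omega_3)\ge\frac92,
\]
and consequently
\[
\Big(\frac13\sum_{i=1}^3\lambda_1(\omega_i)^p\Big)^{1/p}\ge\frac32\Big(N-\frac12\Big)\qquad\text{for every }p\ge1 .
\]
In either inequality, equality holds if and only if $\omega_i=S_i\cap\S^{N-1}$ for all $i$, up to an isometry and to sets of zero capacity.
\end{theorem}

Adding a variable does not change the characteristic constant of a cone. Hence the first inequality becomes stronger as $N$ increases, and the higher dimensional cases are not formal consequences of the case $N=3$.

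\begin{remark}
Some restriction on $p$ is needed. Take two caps of radius $\eps$ and the complement of their closures. The product of the three eigenvalues is $O(\eps^{N-7})$ if $N \ge 4$, so for $N\ge8$ the lunes are not optimal when $p>0$ is small.
\end{remark}

\begin{remark}
The inequality in Theorem \ref{thm: gauss} holds, for locally Lipschitz triples, with $\gamma$ replaced by any probability measure $e^{-W}d\gamma$ with $W$ convex. Indeed, such a measure is the image of $\gamma$ under a $1$-Lipschitz map $T$ \cite{Ca00}, and it suffices to consider $v_i\circ T$. This use of the contraction theorem is borrowed from Beck and Jerison \cite{BJ}.
\end{remark}

\subsection{Main results: monotonicity formulae and decay estimates}

\begin{corollary}\label{cor: ACF}
Let $N\ge2$, and let $u_1,u_2,u_3$ be continuous and nonnegative, with $u_iu_j\equiv0$ for $i\ne j$.
\begin{itemize}
\item[(i)] If the $u_i$ are subharmonic in $B_1$, then
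\[
r\mapsto\frac1{r^9}\prod_{i=1}^3\int_{B_r}\frac{|\nabla u_i|^2}{|x|^{N-2}}\,dx\quad\text{is non-decreasing in }(0,1).
\]
\item[(ii)] If the $u_i$ have polynomial growth in $\R^N\times[-1,0]$ and $\pa_tu_i\le\Delta u_i$, then
\[
t\mapsto\frac1{t^{9/2}}\prod_{i=1}^3\int_{\R^N}u_i^2(\sqrt{2t}\,x,-t)\,d\gamma(x)\quad\text{is non-decreasing in }(0,1).
\]
\end{itemize}
\end{corollary}

Both quantities are constant for $u_i=Y_i$, so the exponents are optimal. Unlike Almgren's formula, these formulae require no reflection law at the interfaces. For this reason the next two results need no symmetry of the matrix $(a_{ij})$, and they hold for subsolutions.

\begin{theorem}\label{thm: decay}
Let $\Omega\subset\R^N$ be open, $N\ge2$, and let $M,a_0>0$, $\beta\ge1$ and $a_{ij}\ge a_0$. Suppose that $u_1,\dots,u_k\in C(\Omega)\cap H^1_\loc(\Omega)$ satisfy
\begin{equation}\label{subsystem}
0\le u_i\le M,\qquad-\Delta u_i\le Mu_i-\beta u_i\sum_{j\ne i}a_{ij}u_j^2\qquad\text{in }\Omega.
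\end{equation}
Then, for every compact $K\subset\Omega$ and all distinct indices $i,j,l$,
\[
\min\{u_i,u_j,u_l\}\le C\beta^{-3/10}\qquad\text{in }K,
\]
where $C$ depends only on $N$, $M$, $a_0$ and $\operatorname{dist}(K,\pa\Omega)$.
\end{theorem}

At the points of the interface where three densities share the largest value, this removes from \cite[Theorem 1.9]{SZ} the loss $\eps$, the assumption $a_{ij}=1$ and the nontriviality of the limit. It says nothing about the singular points at which only two densities dominate.

\begin{theorem}\label{thm: liouville}
Let $a_{ij}>0$, and let $U_1,U_2,U_3\in C^2(\R^N)$ be nonnegative and nontrivial, with
\[
\Delta U_i\ge U_i\sum_{j\ne i}a_{ij}U_j^2,\qquad U_i(x)\le C(1+|x|)^{d_i}\qquad\text{in }\R^N,
\]
where $d_i\ge0$. Then $d_1+d_2+d_3\ge9/2$.
\end{theorem}

Both theorems are sharp. By \cite[Theorem 1.6]{BTWW}, the system $\Delta U_i=U_i\sum_{j\ne i}U_j^2$ with three components has a positive solution in $\R^2$ with growth $|x|^{3/2}$. The functions $\beta^{-3/10}U_i(\beta^{1/5}x)$ are then uniformly bounded solutions of \eqref{subsystem} in $B_1$.

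\subsection{Main results: optimal triples}

We prove Theorem \ref{thm: gauss} by deforming the mean of the three quotients into their maximum. For $\lambda\in\R^3$ and $\tau>0$, let
\[
G_\tau(\lambda):=\frac1\tau\log\Big(\frac13\sum_{i=1}^3e^{\tau(\lambda_i-3/2)}\Big),\qquad G_0(\lambda):=\frac13\sum_{i=1}^3\Big(\lambda_i-\frac32\Big),
\]
and for $\tau\ge0$ let
\[
g(\tau):=\inf_{\mf v\in\cA_N}G_\tau\big(R(v_1),R(v_2),R(v_3)\big).
\]

\begin{definition}
A triple $\mf u\in\cA_N$ is \emph{$\tau$-optimal} if it attains $g(\tau)$ and is normalized by
\[
\int u_i^2\,d\gamma=m_i:=\frac{e^{\tau\lambda_i}}{\sum_je^{\tau\lambda_j}},\qquad\text{where }\lambda_i:=R(u_i).
\]
\end{definition}

The heart of the paper is the following estimate.

\begin{theorem}\label{thm: key}
Let $N\ge3$, $\tau\ge0$, and let $\mf u$ be $\tau$-optimal. Then, after a rotation, $\mf u$ depends only on $(x_1,x_2)$, and
\[
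\bar\lambda:=\sum_{i=1}^3m_i\lambda_i\le\frac32 .
\]
If equality holds, then $\mf u$ is a $Y$-triple.
\end{theorem}

Although this is an upper bound, it leads to the desired lower bound. It implies that $\tau g(\tau)$ is non-increasing, so that a failure of Theorem \ref{thm: gauss} would persist as $\tau\to+\infty$. In that limit optimal triples become homogeneous, and they can be identified.

The proof of Theorem \ref{thm: key} has three steps. First, translations show that $\mf u$ depends on two variables. This idea comes from the theory of Gaussian isoperimetry and noise stability, see \cite{BBJ,HT,MN}. Second, variations along a third variable give a stability inequality for the signed function $w$ built from $\mf u$ on a double cover of the plane. Tested with the generator of dilations, it bounds $\Delta w$ by the variance of the $\lambda_i$. Third, the same inequality says that the derivatives of $w$ are ground states. Their nodal sets are therefore very simple, as in the work of Helffer, M. and T. Hoffmann-Ostenhof and Owen \cite{HHOO} on Aharonov--Bohm operators. We combine this with the planar isoperimetric inequality to get a sharp bound for the integral of $\det D^2w$. That bound was suggested by Leggett's estimate for a current flowing around a ring \cite{Le}. The last step is specific to three phases, and we do not treat four or more.

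\subsection*{Structure of the paper and notation}

Section \ref{sec: prel} collects the known facts that we use. Theorem \ref{thm: key} is proved in Sections \ref{sec: I} and \ref{sec: II}. Theorems \ref{thm: gauss} and \ref{thm: sphere} and Corollary \ref{cor: ACF} are proved in Section \ref{sec: ineq}, and Theorems \ref{thm: decay} and \ref{thm: liouville} in Section \ref{sec: decay}.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(\gamma)$, and $L:=\Delta-x\cdot\nabla$ for the Ornstein--Uhlenbeck operator. For a triple $\mf u$ we set $\hat u_i:=u_i-\sum_{j\ne i}u_j$.

\section{Preliminaries}\label{sec: prel}

\subsection{The Gaussian Rayleigh quotient}

Let $v\in H^1(\gamma)$ and $\phi=v\sqrt\gamma$. For every unit vector $e$, an integration by parts gives
\begin{equation}\label{oscillator}
\|\pa_ev\|^2=\int_{\R^N}(\pa_e\phi)^2+\Big(\frac{(e\cdot x)^2}4-\frac12\Big)\phi^2\,dx .
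\end{equation}
Thus $v\mapsto\phi$ identifies $H^1(\gamma)$ with $\{\phi\in H^1(\R^N):|x|\phi\in L^2(\R^N)\}$, and $H^1(\gamma)$ embeds compactly in $L^2(\gamma)$.

Suppose that $v=|x|^d\varphi(x/|x|)$ with $d>0$, and let $\mu$ be the Rayleigh quotient of $\varphi$ on $\S^{N-1}$. Since $\int|x|^{2d}d\gamma=(2d+N-2)\int|x|^{2d-2}d\gamma$, we have
\begin{equation}\label{homog}
R(v)=\frac{d^2+\mu}{2d+N-2}.
\end{equation}
In particular $R(v)=d$ when $\mu=d(d+N-2)$, and $R(Y_i)=3/2$.

\begin{lemma}\label{lem: cones}
Let $\mf v\in\cA_2$ be homogeneous of degree $d>0$, with $R(v_i)\le3/2$ for every $i$. Then $\mf v$ is a $Y$-triple.
\end{lemma}

\begin{proof}
Write $v_i=r^d\varphi_i(\theta)$, and let $\ell_i$ be the measure of $\{\varphi_i>0\}\subset\S^1$. By \eqref{homog} and Wirtinger's inequality,
\[
\frac32\ge\frac{d^2+\mu_i}{2d}\ge\sqrt{\mu_i}\ge\frac\pi{\ell_i}.
\]
As $\sum_i\ell_i\le2\pi$, all these inequalities are equalities. Hence $d=3/2$, and $\varphi_i$ is the first eigenfunction of an arc of length $2\pi/3$.
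\end{proof}

\subsection{Segregated configurations in the plane}

We use the following regularity theorem. The Lipschitz continuity is due to Conti, Terracini and Verzini \cite[Section 8]{CTVi}. For the structure of the nodal set we refer to Tavares and Terracini \cite[Theorem 1.1 and Section 8]{TT}.

\begin{theorem}\label{thm: reg}
Let $u_1,u_2,u_3\in H^1_\loc(\R^2)$ be nonnegative and not all zero, with $u_iu_j=0$ for $i\ne j$. Assume that, for some constants $\lambda_i$ and in the sense of distributions,
\begin{equation}\label{extremality}
-Lu_i\le\lambda_iu_i,\qquad-L\hat u_i\ge\lambda_iu_i-\sum_{j\ne i}\lambda_ju_j,\qquad i=1,2,3.
\end{equation}
Then $\mf u$ is locally Lipschitz. The set $\Gamma=\{\mf u=\mf0\}$ is the union of a locally finite set $\Sigma$ and a locally finite family of $C^{1,\alpha}$ arcs, which meet only at points of $\Sigma$, with equal angles. At each point of $\Gamma\setminus\Sigma$, $|\nabla\mf u|$ has the same nonzero limit from the two sides.
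\end{theorem}

The quoted papers deal with the Laplacian in bounded domains. They apply in every ball to $\phi_i=u_i\sqrt\gamma$, with the nonlinearities $f_i(x,s)=(\lambda_i+1-|x|^2/4)s$.

If only $u_i$ is nontrivial in a disc, then by \eqref{extremality} it solves $-Lu_i=\lambda_iu_i$ there, and so it is positive. Therefore the two sides of an arc of $\Gamma$ are occupied by different components $u_i$ and $u_j$. Near the arc, \eqref{extremality} gives
\begin{equation}\label{two phases}
-L(u_i-u_j)=\lambda_iu_i-\lambda_ju_j .
\end{equation}

\subsection{On planar linear equations}\label{sub: HW}

Consider $\Delta f+B\cdot\nabla f+cf=0$ in a planar domain, with $B$ and $c$ bounded. A bounded solution in a punctured disc extends to a solution in the disc, and solutions belong to $W^{2,q}_\loc$ for every $q<\infty$. By the theorem of Hartman and Wintner \cite{HW}, a nontrivial solution is asymptotic, near each of its zeros, to a nonzero homogeneous harmonic polynomial. In particular unique continuation holds. Moreover, around a zero at which $\nabla f$ vanishes there are at least four sectors in which $f$ has alternating signs.

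\section{Optimal triples I: reduction to the plane}\label{sec: I}

In this section and in the next one, $N\ge3$ and $\tau\ge0$ are fixed. A $Y$-triple shows that $g(\tau)\le0$. The function $G_\tau$ is strictly increasing in each variable, and $G_\tau\ge G_0$ by Jensen's inequality. Hence the direct method shows that $\tau$-optimal triples exist. We fix one of them, $\mf u$.

For $\mf v\in\cA_N$ let $\delta_i:=R(v_i)-\lambda_i$. Since $\pa_iG_\tau(\lambda)=m_i$ and $D^2G_\tau$ is bounded, minimality gives
\begin{equation}\label{min 1}
\sum_im_i\delta_i\ge-C|\delta|^2 .
\end{equation}
As a consequence,
\begin{equation}\label{min 2}
\begin{split}
\cE(\mf v)&:=\sum_i\big(\|\nabla v_i\|^2-\lambda_i\|v_i\|^2\big)=\sum_i\|v_i\|^2\delta_i\\
&\ge-C|\delta|^2-|\delta|\sum_i\big|\|v_i\|^2-m_i\big| .
\end{split}
\end{equation}

\begin{lemma}\label{lem: extremality}
The inequalities \eqref{extremality} hold in $\R^N$. For every $b>0$, the functions $e^{b|x|}u_i$ and $e^{b|x|}|\nabla u_i|$ belong to $L^2(\gamma)$. Finally,
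\begin{equation}\label{multiplier}
\langle\nabla u_i,\nabla(\zeta u_i)\rangle=\lambda_i\langle u_i,\zeta u_i\rangle
\end{equation}
for every locally Lipschitz $\zeta$ such that $|\zeta|+|\nabla\zeta|\le Ce^{C|x|}$.
\end{lemma}

\begin{proof}
By strict monotonicity of $G_\tau$, the function $u_j$ minimizes $R$ among the nonnegative functions which vanish wherever $u_j$ does. Let $0\le\varphi\in C_c^\infty(\R^N)$, let $t>0$ be small, and set $v_j=(u_j-t\varphi)^+$. Then
\[
0\le\|\nabla v_j\|^2-\lambda_j\|v_j\|^2\le-2t\big(\langle\nabla u_j,\nabla\varphi\rangle-\lambda_j\langle u_j,\varphi\rangle\big)+O(t^2).
\]
This proves the first inequality in \eqref{extremality}, and shows that $\delta_j=O(t)$.

Now fix $i$, keep these $v_j$ for $j\ne i$, and set $v_i=(\hat u_i+t\varphi)^+$. Then $\mf v\in\cA_N$ and $\hat v_i=\hat u_i+t\varphi$. Since $s\mapsto(s^+)^2$ is of class $C^{1,1}$,
\[
\cE(\mf v)=2t\Big(\langle\nabla\hat u_i,\nabla\varphi\rangle-\Big\langle\lambda_iu_i-\sum_{j\ne i}\lambda_ju_j,\varphi\Big\rangle\Big)+O(t^2).
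\]
In particular $\cE(\mf v)=O(t)$, so that $\delta_i=O(t)$ as well. By \eqref{min 2} we have $\cE(\mf v)\ge-Ct^2$, and the second inequality in \eqref{extremality} follows.

For bounded Lipschitz $\zeta$, the variation $(1+t\zeta)u_i$ gives \eqref{multiplier}. Replacing $\zeta$ by $\zeta^2$, we obtain $\|\nabla(\zeta u_i)\|^2=\lambda_i\|\zeta u_i\|^2+\|u_i\nabla\zeta\|^2$. With $\zeta=e^{b\min\{|x|,\rho\}}$ and \eqref{oscillator}, this implies
\[
\int\Big(\frac{|x|^2}4-\frac N2-\lambda_i-b^2\Big)\zeta^2u_i^2\,d\gamma\le0 .
\]
Hence $\|\zeta u_i\|$, and then $\|\nabla(\zeta u_i)\|$, are bounded independently of $\rho$. This gives the integrability, and \eqref{multiplier} extends by approximation.
\end{proof}

\begin{lemma}\label{lem: reduction}
We have
\begin{equation}\label{balance}
\sum_i\int x\,u_i^2\,d\gamma=0,
\end{equation}
and after a rotation $\mf u$ depends only on $(x_1,x_2)$.
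\end{lemma}

\begin{proof}
Let $\phi_i=u_i\sqrt\gamma$ and $b_i=m_i^{-1}\int xu_i^2\,d\gamma$. If we translate all the $\phi_i$ by a vector $z$, then $\delta_i=\frac12z\cdot b_i+\frac14|z|^2$ by \eqref{oscillator}. Thus \eqref{min 1} gives \eqref{balance}, and the three vectors $b_i$ lie in a plane through the origin. Let $e$ be a unit vector orthogonal to this plane, and let $s=e\cdot x$. We show that $\pa_e\mf u=0$.

First we replace $\phi_i(x)$ by $\phi_i(x+tse)$. The first order condition in \eqref{min 1} reads $\sum_i\int(\pa_e\phi_i)^2=\frac14\sum_i\int s^2\phi_i^2$. By \eqref{oscillator}, and since $\sum_im_i=1$,
\begin{equation}\label{virial}
\sum_i\|\pa_eu_i\|^2=\frac12\Big(\sum_i\int s^2u_i^2\,d\gamma-1\Big).
\end{equation}
Next we take $v_i(x)=u_i(x+te)$. Then $R(v_i)$ is the Rayleigh quotient of $u_i$ for the measure $e^{ts}d\gamma$. By \eqref{multiplier},
\[
\int\big(|\nabla u_i|^2-\lambda_iu_i^2\big)e^{ts}\,d\gamma=\frac12\int u_i^2\,Le^{ts}\,d\gamma=\frac12\int(t^2-ts)e^{ts}u_i^2\,d\gamma .
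\]
Since $\int su_i^2\,d\gamma=0$, it follows that
\[
\delta_i=\frac{t^2}2\Big(1-\frac1{m_i}\int s^2u_i^2\,d\gamma\Big)+O(t^3).
\]
Now \eqref{min 1} yields $\sum_i\int s^2u_i^2\,d\gamma\le1$, and \eqref{virial} gives $\pa_e\mf u=0$.
\end{proof}

From now on we regard $\mf u$ as a function on $\R^2$, where Theorem \ref{thm: reg} applies. Let $D_i=\{u_i>0\}$, and let $P\subset\Sigma$ be the set of points at which an odd number of arcs meet.

\begin{lemma}\label{lem: topology}
Each $D_i$ is connected. The set $P$ has at most two points, and if it has two, then one of the $D_i$ is bounded.
\end{lemma}

\begin{proof}
Let $D$ be a component of $D_i$. Since $-Lu_i=\lambda_iu_i$ in $D$ and $u_i=0$ on $\pa D$, we have $R(u_i1_D)=\lambda_i$. Replacing $u_i$ by a multiple of $u_i1_D$, we obtain another $\tau$-optimal triple. Its nodal set has empty interior by Theorem \ref{thm: reg}, and so $D=D_i$.

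Adjacent sectors at a point of $\Sigma$ belong to different sets $D_i$. Hence all three sets appear at each point of $P$. Suppose that $p_1,p_2\in P$ are distinct, and for each $i$ join them by a simple arc $c_i$ whose interior lies in $D_i$. The three arcs divide the plane into three regions. Let $\{i,j,l\}=\{1,2,3\}$. The connected set $D_i$ avoids the Jordan curve $c_j\cup c_l$ and contains the interior of $c_i$. Therefore it does not meet the region whose boundary is $c_j\cup c_l$. Since each region misses one of the $D_i$, there is no third point in $P$. The set $D_i$ missed by the unbounded region is bounded.
\end{proof}

\section{Optimal triples II: stability and the Hessian estimate}\label{sec: II}

\subsection{The signed function}

Let $\cM$ be the double cover of $\R^2$ branched at $P$, and let $\iota$ be the involution which exchanges the sheets. According as $P$ has $0$, $1$ or $2$ points, $\cM$ is a pair of planes, a plane, or an open cylinder. We use the letter $\Sigma$ also for the preimage of $\Sigma$ in $\cM$.

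Locally in $\R^2\setminus\Sigma$ there are exactly two ways to give a sign to $u_1+u_2+u_3$ so that it changes across each arc of $\Gamma$. A loop around a point of $\Sigma$ exchanges the two choices if and only if the point lies in $P$. We thus obtain a function $w$ on $\cM$ such that $w\circ\iota=-w$ and $|w|=u_1+u_2+u_3$. By \eqref{two phases},
\begin{equation}\label{eq w}
Lw+Vw=0\quad\text{in }\cM\setminus\Sigma,\qquad\text{where }V:=\lambda_i\text{ on }D_i .
\end{equation}

Derivatives are taken with respect to $x\in\R^2$. The product of two odd functions on $\cM$ is a function on $\R^2$, and all integrals are taken over $\R^2$. Let $\cH$ be the space of odd functions $f\in H^1_\loc(\cM\setminus\Sigma)$ with $\|f\|+\|\nabla f\|<\infty$, and let
\[
Q(f,\psi):=\int\big(\nabla f\cdot\nabla\psi-Vf\psi\big)\,d\gamma,\qquad Q(f):=Q(f,f).
\]
Points have zero capacity, so the smooth odd functions with compact support in $\cM\setminus\Sigma$ are dense in $\cH$.

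Near $p\in P$ we use on $\cM$ the complex coordinate $\xi=\sqrt{x-p}$. In this coordinate $4|\xi|^2L=\Delta_\xi+B\cdot\nabla_\xi$, with $B$ smooth. Hence the facts recalled in Section \ref{sub: HW} apply, at every point of $\cM$, to locally bounded solutions of $Lf+cf=0$ in $\cM\setminus\Sigma$ with $c$ bounded.

\begin{lemma}\label{lem: identities}
Let $f_e:=e\cdot\nabla w$ for $e\in\R^2$, and $X:=x\cdot\nabla w-\bar\lambda w$. Then $f_e\in C^1(\cM)$, the functions $w,f_e,X$ belong to $\cH$, and for every $\psi\in\cH$
\[
Q(w,\psi)=0,\qquad Q(f_e,\psi)=-\langle f_e,\psi\rangle,\qquad Q(X,\psi)=-2\langle\Delta w,\psi\rangle .
\]
\end{lemma}

\begin{proof}
The potential $V$ jumps only where $w=0$. Hence $Vw$ is locally Lipschitz in $\cM\setminus\Sigma$, with gradient $V\nabla w$. Differentiating \eqref{eq w}, we find that in $\cM\setminus\Sigma$
\begin{equation}\label{eq f}
Lf_e+(V-1)f_e=0,\qquad LX+VX=2\Delta w .
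\end{equation}
As $\mf u$ is locally Lipschitz, $f_e$ is locally bounded, and so it extends to a $C^1$ solution on $\cM$. Caccioppoli's inequality and Lemma \ref{lem: extremality} give $(1+|x|)|\nabla f_e|\in L^2(\gamma)$. Therefore $f_e,X\in\cH$, and the identities follow by density.
\end{proof}

\subsection{The stability inequality}

The next lemma is the only place where the third variable is used.

\begin{lemma}\label{lem: stability}
For every $f\in\cH$ we have $Q(f)+\|f\|^2\ge0$. If equality holds, then $Q(f,\psi)+\langle f,\psi\rangle=0$ for every $\psi\in\cH$.
\end{lemma}

\begin{proof}
The second assertion follows from the first. To prove the first, we may assume that $f$ is smooth, with compact support in $\cM\setminus\Sigma$. On this support $w$ is of class $C^2$, and $\nabla w\ne0$ where $w=0$. Thus, for small $|s|$, the nodal arcs of $w+sf$ are small perturbations of those of $w$. Accordingly $|w+sf|=u_1^s+u_2^s+u_3^s$ with $\mf u^s\in\cA_2$ and $\mf u^0=\mf u$, and the functions $s\mapsto\|u_i^s\|^2$ and $s\mapsto\|\nabla u_i^s\|^2$ are differentiable at $0$. The set of points which change phase has measure $O(s)$, and on it $w+sf=O(s)$. Hence
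\[
\cE(\mf u^s)=Q(w+sf)+o(s^2)=s^2Q(f)+o(s^2).
\]
Let $\eta:\R\to\R$ be odd, bounded and Lipschitz, and define $\mf v\in\cA_N$ by
\[
\mf v(x):=\mf u^{t\eta(x_3)}(x_1,x_2).
\]
Since $\eta$ has zero Gaussian mean, we have $\|v_i\|^2-m_i=o(t)$ and $\delta_i=o(t)$ for each $i$. By \eqref{min 2}, $\cE(\mf v)\ge-o(t^2)$. On the other hand,
\[
\cE(\mf v)=t^2\Big(Q(f)\int_\R\eta^2\,d\gamma+\|f\|^2\int_\R(\eta')^2\,d\gamma\Big)+o(t^2).
\]
So the bracket is nonnegative. We conclude by letting $\eta$ tend to the identity function in $H^1(\gamma)$.
\end{proof}

Let $\sigma^2:=\sum_im_i(\lambda_i-\bar\lambda)^2$ be the variance of the $\lambda_i$.

\begin{lemma}\label{lem: variance}
We have $\|\Delta w\|\le\sigma$ and $\|X\|\le2\sigma$. If $\|\Delta w\|=\sigma$, then $\sigma=0$.
\end{lemma}

\begin{proof}
Let $Z=(V-\bar\lambda)w$, so that $\|Z\|=\sigma$. Equation \eqref{eq w} reads $\Delta w=X-Z$. By Lemmas \ref{lem: identities} and \ref{lem: stability},
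\[
0\le Q(X)+\|X\|^2=2\langle Z,X\rangle-\|X\|^2=\|Z\|^2-\|X-Z\|^2=\sigma^2-\|\Delta w\|^2 .
\]
Both estimates follow. In the case of equality, Lemma \ref{lem: stability} gives $-2\Delta w+X=0$, that is, $X=2Z$. Now $X$ is of class $C^1$ in $\cM\setminus\Sigma$, while $\nabla Z$ jumps across an arc between $D_i$ and $D_j$ unless $\lambda_i=\lambda_j$. As $\R^2\setminus\Sigma$ is connected, all the $\lambda_i$ coincide.
\end{proof}

\subsection{The nodal sets of the derivatives}

By Lemmas \ref{lem: identities} and \ref{lem: stability}, the functions $f_e$ are ground states of $Q$. Steps 1 and 2 below follow the classical arguments of Courant and Cheng \cite{Ch}. For a similar statement in bounded domains with holes, see \cite{HHOO}.

\begin{lemma}\label{lem: nodal}
Assume that $f_e\not\equiv0$ for every unit vector $e$. Then $P$ consists of a single point $p$, and $\nabla w\ne0$ away from $p$. For every unit vector $e$, the set
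\[
C_e:=\{x\in\R^2\setminus\{p\}:|f_e(x)|=0\}
\]
is a connected $C^1$ curve, homeomorphic to an open interval, on which $\nabla f_e\ne0$.
\end{lemma}

\begin{proof}
\textbf{Step 1)} \emph{$P\ne\emptyset$, and the sets $\cM_e^\pm:=\{\pm f_e>0\}\subset\cM$ are connected.}

Let $D$ be a component of $\{|f_e|>0\}\subset\R^2$. Then $f_e1_D\in\cH$, and by Lemma \ref{lem: identities}
\[
Q(f_e1_D)=Q(f_e,f_e1_D)=-\|f_e1_D\|^2 .
\]
By Lemma \ref{lem: stability}, $f_e1_D$ solves the first equation in \eqref{eq f}. By unique continuation it cannot vanish on an open set, so $D$ is the only component. As $f_e$ is odd, the projection maps each of $\cM_e^\pm$ homeomorphically onto $D$. Hence both sets are connected.

If $P$ were empty, each $f_e$ would have constant sign on a fixed sheet of $\cM$. But the integral of $f_e$ over that sheet is linear in $e$, and so it vanishes for some unit vector. This is a contradiction. Thus $P\ne\emptyset$, and $\cM$ is a plane or a cylinder. We regard it as an open subset of the oriented sphere.

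\medskip
\noindent\textbf{Step 2)} \emph{The differential of $f_e$ on $\cM$ is nonzero at each zero of $f_e$.}

Otherwise there are four consecutive sectors around that zero in which $f_e$ has alternating signs. Joining the two positive sectors inside $\cM_e^+$, we obtain a Jordan curve through the zero which separates the two negative sectors. This contradicts the connectedness of $\cM_e^-$.

\medskip
\noindent\textbf{Step 3)} \emph{The functions $f_e$ have at most two common zeros in $\cM$.}

Suppose that $z_1,z_2,z_3$ are distinct common zeros. We call \emph{$e$-tripod} a union of three simple $C^1$ arcs which join a point of $\cM_e^+$ to $z_1,z_2,z_3$, are otherwise disjoint and contained in $\cM_e^+$, and reach the $z_h$ transversally to $\{f_e=0\}$. By Steps 1 and 2, an $e$-tripod exists for every unit vector $e$. We give it the sign $\pm1$ determined by the cyclic order of the arcs at their common point.

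An $e$-tripod and a $(-e)$-tripod together form three arcs in the sphere which have the same endpoints and are otherwise disjoint. Their cyclic orders at the two endpoints are opposite. Hence all $e$-tripods have the same sign $s(e)$, and $s(-e)=-s(e)$. On the other hand, an $e$-tripod is also an $e'$-tripod for $e'$ close to $e$, because $f_{e'}\to f_e$ in $C^1_\loc(\cM)$ and $f_{e'}(z_h)=0$. So $s$ is locally constant on $\S^1$, a contradiction.

\medskip
\noindent\textbf{Step 4)} \emph{Conclusion.}

The branch points are common zeros, since the $f_e$ are odd. Any other common zero $z$ would come together with $\iota(z)\ne z$. Since $P\ne\emptyset$, Step 3 shows that there is no such $z$. Thus $\nabla w\ne0$ away from $P$. A bounded $D_i$ would contain a maximum point of $u_i$, so all the $D_i$ are unbounded. By Lemma \ref{lem: topology}, $P=\{p\}$, and $\cM$ is a plane.

By Step 2, $\{f_e=0\}$ is a one-dimensional $C^1$ submanifold and a closed subset of $\cM$. Each of its components separates the plane, so by Step 1 it is connected. The involution $\iota$ acts on it with exactly one fixed point. It is therefore a line and not a circle, and $\iota$ exchanges its two halves. Each open half projects homeomorphically onto $C_e$.
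\end{proof}

\subsection{The Hessian estimate}

\begin{proposition}\label{prop: hessian}
We have
\[
-2\int\det D^2w\,d\gamma\le\frac12\|\nabla w\|^2 .
\]
\end{proposition}

\begin{proof}
If $f_e\equiv0$ for some unit vector $e$, then $\det D^2w\equiv0$ and there is nothing to prove. So we may apply Lemma \ref{lem: nodal}. Let $f_1=\pa_1w$ and $f_2=\pa_2w$, and let $\vartheta\in\R/\pi\mathbb Z$ be the direction of $\nabla w$. This is a $C^1$ function on $\R^2\setminus\{p\}$, whose level sets are the curves $C_e$. We set
\[
\rho:=\gamma|\nabla w|^2,\qquad J:=\gamma(f_1\nabla f_2-f_2\nabla f_1)=\rho\nabla\vartheta .
\]
The field $J$ is single valued and continuous in $\R^2\setminus\{p\}$, and $(1+|x|)|J|\in L^1(\R^2)$. It is bounded near $p$, because there $f_h=O(|\xi|)$ and $\nabla f_h=O(|\xi|^{-1})$. Write $x^\perp=(-x_2,x_1)$. By \eqref{eq f} and a direct computation,
\begin{equation}\label{div curl}
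\operatorname{div}J=0,\qquad\operatorname{curl}J=2\gamma\det D^2w-x^\perp\cdot J
\end{equation}
away from $p$. Since $J$ is bounded near $p$, these identities hold in the sense of distributions in $\R^2$.

Thus $J=(-\pa_2\Phi,\pa_1\Phi)$, where $\Phi$ is locally Lipschitz in $\R^2$ and of class $C^1$ away from $p$. As $\nabla\Phi\in L^1(\R^2)$, by Sobolev's inequality we can choose the additive constant so that $\Phi\in L^2(\R^2)$. Integrating the second identity in \eqref{div curl}, we get
\begin{equation}\label{det}
2\int\det D^2w\,d\gamma=\int x^\perp\cdot J\,dx=\int x\cdot\nabla\Phi\,dx .
\end{equation}

On $C_e$ we have $J=\pm\gamma f_{e^\perp}\nabla f_e$, which is nonzero and normal to $C_e$. So $\nabla\Phi$ is nonzero and tangent to $C_e$, and $\Phi$ is strictly monotone along this connected curve. It follows that, for $t\ne\Phi(p)$, the level set $\Lambda_t=\{\Phi=t\}$ is a union of $C^1$ curves on which $\vartheta$ is injective. Since $\nabla\vartheta$ is tangent to $\Lambda_t$,
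\[
\int_{\Lambda_t}|\nabla\vartheta|\,ds\le\pi .
\]
Let $A(t)$ be the area of $\{\Phi>t\}$ if $t>0$, and the area of $\{\Phi<t\}$ if $t<0$. It is finite because $\Phi\in L^2(\R^2)$. By the isoperimetric and Cauchy--Schwarz inequalities, for $t\ne0,\Phi(p)$ we have
\[
4\pi A(t)\le\Big(\int_{\Lambda_t}ds\Big)^2\le\pi\int_{\Lambda_t}\frac{ds}{|\nabla\vartheta|}=\pi\int_{\Lambda_t}\frac{\rho}{|\nabla\Phi|}\,ds .
\]
Integrating in $t$ and using the coarea formula, we obtain $4\int|\Phi|\,dx\le\int\rho\,dx$. In particular $\Phi\in L^1(\R^2)$, and we can integrate by parts in \eqref{det}. This gives
\[
-2\int\det D^2w\,d\gamma=2\int\Phi\,dx\le\frac12\int\rho\,dx=\frac12\|\nabla w\|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: key}]
The first assertion is Lemma \ref{lem: reduction}. Since $\|\nabla u_i\|^2=\lambda_im_i$, we have $\|\nabla w\|^2=\bar\lambda>0$. Testing the equations of $f_1$ and $f_2$ with these same functions, we find
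\[
\|D^2w\|^2=\int(V-1)|\nabla w|^2\,d\gamma=\sum_im_i\lambda_i(\lambda_i-1)=\bar\lambda^2-\bar\lambda+\sigma^2 .
\]
In the plane $|D^2w|^2=(\Delta w)^2-2\det D^2w$. Hence, by Proposition \ref{prop: hessian},
\[
\bar\lambda^2-\bar\lambda+\sigma^2\le\|\Delta w\|^2+\frac12\bar\lambda .
\]
Together with Lemma \ref{lem: variance}, this yields
\[
\bar\lambda\Big(\frac32-\bar\lambda\Big)\ge\sigma^2-\|\Delta w\|^2\ge0,
\]
and so $\bar\lambda\le3/2$. If $\bar\lambda=3/2$, then $\|\Delta w\|=\sigma$, and Lemma \ref{lem: variance} gives $\sigma=0$ and $X=0$. Thus $\lambda_i=3/2$ for every $i$, and $\mf u$ is homogeneous of degree $3/2$. By Lemma \ref{lem: cones} it is a $Y$-triple.
\end{proof}

\section{The three-phase inequality and the monotonicity formulae}\label{sec: ineq}

We first describe the optimal triples when $\tau$ is large.

\begin{lemma}\label{lem: large tau}
Let $N\ge3$ and $\tau_n\to+\infty$, and let $\mf u_n$ be $\tau_n$-optimal. Then $\lambda_{i,n}\to3/2$ and $m_{i,n}\to1/3$ for every $i$.
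\end{lemma}

\begin{proof}
It suffices to prove the convergence along a subsequence. From $g(\tau_n)\le0$ we get $\lambda_{i,n}\le3/2+(\log3)/\tau_n$. Let $t_i=\max_j\lambda_{j,n}-\lambda_{i,n}$. Then $m_{i,n}\le e^{-\tau_nt_i}$, and so
\[
\sigma_n^2\le\sum_im_{i,n}t_i^2\le3\tau_n^{-2}\to0 .
\]
After rotations, we regard all the $\mf u_n$ as functions on $\R^2$. We may assume that $m_{i,n}\to m_i$, that $\lambda_{i,n}\to\lambda_i\le3/2$, and that $u_{i,n}/\sqrt{m_{i,n}}\to v_i$ weakly in $H^1(\gamma)$ and strongly in $L^2(\gamma)$. Then $\mf v\in\cA_2$, $\|v_i\|=1$ and $0<R(v_i)\le\lambda_i$.

The functions $u_i=\sqrt{m_i}\,v_i$ are not all zero, and they satisfy \eqref{extremality}. By Theorem \ref{thm: reg} their common zero set is negligible. If $m_i=0$, this set would contain $\{v_i>0\}$ up to a null set. Hence all the $m_i$ are positive.

By Lemma \ref{lem: variance},
\[
\sum_i\|x\cdot\nabla u_{i,n}-\bar\lambda_nu_{i,n}\|^2\le4\sigma_n^2\to0 .
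\]
So $\mf v$ is homogeneous of degree $\sum_im_i\lambda_i>0$, and by Lemma \ref{lem: cones} it is a $Y$-triple. In particular $\lambda_i=3/2$. The three points $b_i=\int xv_i^2\,d\gamma$ are the vertices of an equilateral triangle centred at the origin. By \eqref{oscillator} the functions $|x|u_{i,n}$ are bounded in $L^2(\gamma)$, so \eqref{balance} passes to the limit and gives $\sum_im_ib_i=0$. Therefore $m_i=1/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: gauss}]
Adding a variable if necessary, we may assume that $N\ge3$. We have to show that $g(0)=0$. In the definition of $g$ it is enough to consider vectors of quotients in the compact set $\{\lambda_i\ge0,\ \sum_i\lambda_i\le9/2\}$. Hence $g$ is continuous in $[0,+\infty)$.

Let $\tau>0$, and let $\lambda$ and $m$ be associated with a $\tau$-optimal triple. Then $g(\tau')\le G_{\tau'}(\lambda)$ for all $\tau'$, with equality for $\tau'=\tau$. Denoting by $D^+$ the upper right Dini derivative, we deduce that
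\begin{align}
D^+\big(\tau g(\tau)\big)&\le\pa_\tau\big(\tau G_\tau(\lambda)\big)=\bar\lambda-\frac32\le0,\label{dini 1}\\
D^+g(\tau)&\le\pa_\tau G_\tau(\lambda)=\frac1{\tau^2}\sum_im_i\log(3m_i).\label{dini 2}
\end{align}
In \eqref{dini 1} we used Theorem \ref{thm: key}. Thus $\tau g(\tau)$ is nonpositive and non-increasing.

By Lemma \ref{lem: large tau}, as $\tau\to+\infty$ we have $g(\tau)\to0$, and the right-hand side of \eqref{dini 2} is $o(\tau^{-2})$. Integrating \eqref{dini 2} over $(\tau,+\infty)$, we obtain $0\le-g(\tau)\le o(\tau^{-1})$. So $\tau g(\tau)\to0$. A nonpositive, non-increasing function which tends to $0$ at infinity vanishes identically. Hence $g(\tau)=0$ for all $\tau>0$, and $g(0)=0$ by continuity.

If equality holds for $\mf v$, then after normalization $\mf v$ is $0$-optimal, with $\bar\lambda=3/2$. By Theorem \ref{thm: key} it is a $Y$-triple. The converse follows from $R(Y_i)=3/2$.
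\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sphere}]
Let $\varphi_1,\varphi_2,\varphi_3\in H^1(\S^{N-1})$ be nonnegative and nontrivial, with $\varphi_i\varphi_j=0$ for $i\ne j$. Write their Rayleigh quotients as $\alpha_i(\alpha_i+N-2)$, with $\alpha_i>0$. By \eqref{homog}, the function $v_i=|x|^{\alpha_i}\varphi_i(x/|x|)$ has $R(v_i)=\alpha_i$. Theorem \ref{thm: gauss} gives
\begin{equation}\label{sphere}
\alpha_1+\alpha_2+\alpha_3\ge\frac92 .
\end{equation}
Taking for $\varphi_i$ a first eigenfunction of $\omega_i$, we obtain the first inequality. The second one follows because $\alpha\mapsto(\alpha(\alpha+N-2))^p$ is increasing and convex.

If equality holds in either of them, then $\mf v$ is a $Y$-triple. Up to an isometry, $\omega_i$ then contains $S_i\cap\S^{N-1}$ except for a set of zero capacity. Being open and disjoint from the other two sets, $\omega_i$ is also contained in $S_i$. The converse is clear.
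\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: ACF}]
The argument is the standard one of \cite{ACF,Ca93,CTVf}. The factors in both products are non-decreasing, so we only need to consider the values of $r$ or $t$ at which all of them are positive.

(i) Let $I_i(r)$ be the $i$-th integral. For a.e.\ $r$, let $\alpha_i$ be associated with $u_i(r\,\cdot)|_{\S^{N-1}}$ as in \eqref{sphere}. After scaling we may take $r=1$. Let $A_i$ and $B_i$ be the norms of $\pa_\nu u_i$ and $u_i$ in $L^2(\S^{N-1})$. Subharmonicity gives $I_i\le A_iB_i+\frac{N-2}2B_i^2$. Therefore
\[
I_i'=A_i^2+\alpha_i(\alpha_i+N-2)B_i^2\ge2\alpha_iA_iB_i+\alpha_i(N-2)B_i^2\ge2\alpha_iI_i .
\]
By \eqref{sphere}, $r\frac d{dr}\log(I_1I_2I_3)\ge9$.

(ii) Let $v_i^t(x)=u_i(\sqrt{2t}\,x,-t)$ and $H_i(t)=\|v_i^t\|^2$. From $(\Delta-\pa_t)u_i^2\ge2|\nabla u_i|^2$ we get $tH_i'\ge R(v_i^t)H_i$ in the sense of measures. By Theorem \ref{thm: gauss}, $t\frac d{dt}\log(H_1H_2H_3)\ge9/2$.
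\end{proof}

\section{Decay estimates}\label{sec: decay}

For finite $\beta$ the supports overlap, so we need a penalized form of Theorem \ref{thm: gauss} with an error that is summable over the scales. For two phases this scheme goes back to \cite{NTTV,SZlip,Wa14}. Given $k\ge2$ and $A>0$, we consider the following property.

\smallskip
\noindent$(P_{k,A})$ In every dimension $n\ge2$ there exist $C_0\ge0$ and $\nu>0$ such that
\[
\sum_{i=1}^k\|\nabla v_i\|^2+\kappa\sum_{i\ne j}\int_{\R^n}v_i^2v_j^2\,d\gamma\ge kA-C_0\kappa^{-\nu}
\]
for all $\kappa\ge1$ and all nonnegative $v_1,\dots,v_k\in H^1(\gamma)$ with $\|v_i\|=1$.

\begin{lemma}\label{lem: from P}
Assume that the inequality in $(P_{k,A})$ holds in dimension $n=N+1$. Then every solution $(u_1,\dots,u_k)$ of \eqref{subsystem} in $\Omega\subset\R^N$ satisfies
\[
\min_iu_i\le C\beta^{-A/(2A+2)}\qquad\text{in }K,
\]
where $C$ depends only on $N$, $M$, $a_0$, $\operatorname{dist}(K,\pa\Omega)$ and the constants in $(P_{k,A})$.
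\end{lemma}

\begin{proof}
We multiply $u_i$ by $\cosh(\sqrt M\,x_{N+1})$, translate a given point of $K$ to the origin, and rescale. After multiplying $\beta$ by a constant, we may assume that
\[
0\le u_i\le1,\qquad\Delta u_i\ge\beta u_i\sum_{j\ne i}u_j^2\qquad\text{in }B_1\subset\R^{N+1}.
\]
We have to estimate $a:=\min_iu_i(0)$, and we may suppose that $a>0$ and $\beta\ge1$.

Let $\chi\in C_c^\infty(B_{3/4})$ satisfy $0\le\chi\le1$ and $\chi=1$ in $B_{1/2}$. We set $v_i^r(x)=(\chi u_i)(rx)$ and $H_i(r)=\|v_i^r\|^2\le1$. Fix $\bar r<1$ such that $B_{1/(2\bar r)}$ has Gaussian measure at least $1/2$. Since $u_i^2$ is subharmonic, $H_i(r)\ge a^2/2$ for $r\le\bar r$.

We have $rH_i'(r)=\int\Delta\big((v_i^r)^2\big)\,d\gamma$. The terms containing derivatives of $\chi$ are supported in $\{|x|\ge1/(2r)\}$, and $\int_{B_{3/4}}|\nabla u_i|^2\le C$ by Caccioppoli's inequality. Hence
\begin{equation}\label{H'}
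rH_i'(r)\ge2\|\nabla v_i^r\|^2+2\beta r^2\sum_{j\ne i}\int(v_i^r)^2(v_j^r)^2\,d\gamma-Ce^{-c/r^2}.
\end{equation}

Let $r_0=(\beta a^2/2)^{-1/2}$. If $r_0\ge\bar r$, then $a\le C\beta^{-1/2}$ and we are done. Otherwise, for $r\in[r_0,\bar r]$ we have $\beta r^2H_j(r)\ge(r/r_0)^2$. We apply $(P_{k,A})$ to the functions $v_i^r/\|v_i^r\|$ with $\kappa=(r/r_0)^2$, and obtain
\[
r\frac d{dr}\log\prod_iH_i(r)\ge2kA-2C_0\Big(\frac{r_0}r\Big)^{2\nu}-\frac{Ce^{-c/r^2}}{\min_iH_i(r)} .
\]
Let $r_1$ be the first radius in $[r_0,\bar r]$ at which $\min_iH_i(r)\le r^{2kA}$, and let $r_1=\bar r$ if there is none. In both cases $\prod_iH_i(r_1)\le Cr_1^{2kA}$. In $(r_0,r_1)$ the last quotient above is at most $Cr$. Integrating, we find
\[
\frac{(a^2/2)^k}{r_0^{2kA}}\le\frac{\prod_iH_i(r_0)}{r_0^{2kA}}\le C\,\frac{\prod_iH_i(r_1)}{r_1^{2kA}}\le C .
\]
Thus $a\le Cr_0^A=C(\beta a^2)^{-A/2}$, which is the desired estimate.
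\end{proof}

\begin{lemma}\label{lem: penalized}
Property $(P_{3,3/2})$ holds.
\end{lemma}

\begin{proof}
We begin with a rough bound for two phases. In each dimension there is $A>0$ such that the inequality in $(P_{2,A})$ holds with $C_0=0$. Otherwise, by compactness, we would find $v_1=v_2=1$ with $\int v_1^2v_2^2\,d\gamma=0$.

Now let $k=3$. We may assume that $\kappa$ is large, and that $\mf v$ minimizes the left-hand side in $(P_{3,3/2})$. The minimum $E_\kappa$ is at most $9/2$, and
\[
-Lv_i+2\kappa v_i\sum_{j\ne i}v_j^2=\mu_iv_i,\qquad0\le\mu_i\le E_\kappa .
\]
Since $\gamma\le1$, the functions $\phi_i=v_i\sqrt\gamma$ satisfy
\[
-\Delta\phi_i\le\frac{9+n}2\,\phi_i-2\kappa\phi_i\sum_{j\ne i}\phi_j^2\qquad\text{in }\R^n .
\]
As $\int\phi_i^2\,dx=1$, the local estimate for subsolutions shows that the $\phi_i$ are bounded in $\R^n$, uniformly in $\kappa$. They are continuous by elliptic regularity. We apply Lemma \ref{lem: from P} with $k=2$ in unit balls, and find $\nu_1>0$ such that
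\[
\min\{\phi_i,\phi_j\}\le t:=C\kappa^{-\nu_1}\qquad\text{in }\R^n,\text{ for }i\ne j .
\]
Therefore the functions $\psi_i=(\phi_i-t)^+$ satisfy $\psi_i\psi_j=0$ for $i\ne j$. By \eqref{oscillator},
\[
\int|\nabla\psi_i|^2+\frac{|x|^2}4\psi_i^2\,dx\le\int|\nabla\phi_i|^2+\frac{|x|^2}4\phi_i^2\,dx=\|\nabla v_i\|^2+\frac n2\le C .
\]
Moreover, with $\ell=t^{-1/n}$,
\[
1-\int\psi_i^2\,dx\le2t\int_{B_\ell}\phi_i\,dx+\int_{\R^n\setminus B_\ell}\phi_i^2\,dx\le Ct\ell^{n/2}+C\ell^{-2}\le C\kappa^{-\nu}
\]
for some $\nu>0$. Theorem \ref{thm: gauss}, applied to the functions $\psi_i/\sqrt\gamma$, now gives
\[
\frac92+\frac{3n}2\le\frac{E_\kappa+3n/2}{1-C\kappa^{-\nu}},
\]
and hence $E_\kappa\ge9/2-C_0\kappa^{-\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: decay}]
Any three of the components satisfy \eqref{subsystem} with $k=3$. The conclusion follows from Lemma \ref{lem: penalized} and from Lemma \ref{lem: from P} with $A=3/2$.
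\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: liouville}]
Let $H_i(r)=\int U_i^2(rx)\,d\gamma$. Thanks to the polynomial growth, \eqref{H'} holds for all $r>0$, with $\beta=\min a_{ij}$, with no cut-off and with no error term. In particular $H_i(r)\ge H_i(1)>0$ for $r\ge1$. By Lemma \ref{lem: penalized}, for large $r$
\[
r\frac d{dr}\log(H_1H_2H_3)\ge9-Cr^{-2\nu},
\]
so that $H_1H_2H_3\ge cr^9$. Since $H_i(r)\le Cr^{2d_i}$ for $r\ge1$, we conclude that $d_1+d_2+d_3\ge9/2$.
\end{proof}

\end{document}
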